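# Almost global existence for SQG patches near the disk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that patches of the generalized SQG equation that are ε-close to a disk stay regular for times $\varepsilon^{-N}$, with $N$ arbitrary. For the SQG equation itself, which has no parameter available to remove resonances, this holds for all perturbations that are analytic in a sufficiently wide strip. For every $\alpha\in(0,2)$ outside a set of Hausdorff dimension zero, it holds for all perturbations in a Sobolev space. For every $\alpha\in[1,2)$, Sobolev perturbations live for times $\varepsilon^{-3+\eta}$. The best previous lifespan was $\varepsilon^{-2}$, and it excluded SQG.

## 1. Introduction

Consider
$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-1+\alpha/2}\theta,\qquad 0<\alpha<2.$$
The case $\alpha=1$ is the surface quasi-geostrophic (SQG) equation. Let $\theta$ be the indicator of a domain $\mathcal D(t)$ with boundary $X(t,x)=\sqrt{1+2f(t,x)}\,e^{ix}$, where $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$. Up to a constant factor in time, the contour equation is [HHM, BCGS]
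$$f_t=\partial_x\psi(f),\qquad \psi(f)(x)=\int_{\mathcal D}\frac{d\zeta}{|X(x)-\zeta|^\alpha}=\frac1{2-\alpha}\int_{\mathbb T}\frac{(X(y)-X(x))\times X'(y)}{|X(x)-X(y)|^\alpha}\,dy. \tag{1.1}$$
We scale the area to be $\pi$, so all solutions are real with mean zero. We write $f=\sum f_je^{ijx}$ and $\|f\|_r^2=\sum\langle j\rangle^{2r}|f_j|^2$, where $\langle j\rangle=\max(1,|j|)$.

We use the local theory [G, CCCGW, CCG, GP], written in the polar parametrization.

**(LWP)** For $\alpha\in(0,2)$ and an integer $s\ge4$ there are $\delta_s,T_s>0$ such that every datum with $\|f(0)\|_s\le\delta_s$ generates a unique solution in $C([-T_s,T_s];H^s)$.

### Previous results

Whether smooth SQG patches stay regular for all time is open; see [CS] for a recent account. For general data ε-close to the disk, the best known lifespans are the following.

- For $1<\alpha<2$, it is $c\varepsilon^{-2}$, by Berti, Cuccagna, Gancedo and Scrobogna [BCGS].
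- For $0<\alpha<1$, it is $c\varepsilon^{-2}$, by Montalto, Murgante and Scrobogna [MMS].
- For $\alpha=1$, I know of no result beyond the local theory. Both proofs above gain $|\alpha-1|$ derivatives per step, so they fail at $\alpha=1$.

Special global patches are known, both rotating [CCGS] and quasi-periodic [HHM, GIP]. Localized perturbations of a straight front are global [CGI, HSZ], but those proofs use dispersive decay, which is absent on a closed curve.

### New results

Fix integers $N\ge1$ and $s\ge40$.

**Theorem A (SQG).** Let $\alpha=1$. There are $\sigma,\varepsilon_0>0$ such that, if $0<\varepsilon\le\varepsilon_0$ and $\sum_j e^{2\sigma|j|}|f_j(0)|^2\le\varepsilon^2$, then the solution exists in $H^s$ for $|t|\le\varepsilon^{-N}$. On this interval $\|f(t)\|_s\le\varepsilon|\log\varepsilon|^s$.

In particular, the lifespan exceeds every power of $1/\varepsilon$ for data $\varepsilon\phi$ with $\phi$ entire. The same holds for the ellipse with semi-axes $e^{\pm\varepsilon}$. Indeed, there $1+2f=(\cosh2\varepsilon-\sinh2\varepsilon\cos2x)^{-1}$, so $f=O(\varepsilon)$ in every fixed strip.

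**Theorem B (almost every α).** There is a set $\mathcal N\subset(0,2)$ of Hausdorff dimension zero, independent of $N$ and $s$, with the following property. For $\alpha\notin\mathcal N$ there are $s_*\ge s$ and $\varepsilon_0>0$ such that, if $\|f(0)\|_{s_*}\le\varepsilon\le\varepsilon_0$, then the solution exists in $H^s$ for $|t|\le\varepsilon^{-N}$. On this interval
$$\|f(t)\|_s\le2\varepsilon,\qquad \sum_j|j|^{2s}\big(|f_j(t)|-|f_j(0)|\big)^2\le\varepsilon^3 .$$

**Theorem C (every α ≥ 1).** Let $1\le\alpha<2$ and $0<\eta\le1/4$. There are $s_*\ge s$ and $\varepsilon_0>0$ such that, if $\|f(0)\|_{s_*}\le\varepsilon\le\varepsilon_0$, then the solution exists in $H^s$ for $|t|\le\varepsilon^{-3+\eta}$. On this interval $\|f(t)\|_s\le\varepsilon^{1-\eta}$.

There are two limitations. Unlike in [BCGS, MMS], the data are measured in a stronger norm than the one that is controlled. Also, I do not prove the lifespan $\varepsilon^{-N}$ for merely Sobolev data at $\alpha=1$.

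### Method

The starting point is the idea of [BCGS]: paralinearize the contour equation, use the Hamiltonian structure to exclude a harmful subprincipal term, flatten the principal symbol, and apply a normal form. We use it only at frequencies above $\varepsilon^{-A}$, with $A$ much larger than $N$. There the principal symbol is enough, and a classical Hamilton–Jacobi construction replaces the iteration that fails at $\alpha=1$.

To reach such frequencies, we first show that the mass above a much lower cutoff stays extremely small. This needs only a finite-dimensional normal form and weak non-resonance, in the spirit of the semilinear works [BFG, BBGI]. For SQG, the required non-resonance holds at every cutoff $K$ such that $2K+1$ is prime.

**Notation.** We set $D=-i\partial_x$. The projection on $|j|\le K$ is $\Pi_K$, and $\Pi_K^\perp=1-\Pi_K$. The Fourier matrix of an operator $B$ is $(B_{kl})$. *Equivariant* means commuting with translations. *Analytic* means having a bounded holomorphic extension to a complex ball about $0$. Since $f(-t,-x)$ is also a solution, we consider only $t\ge0$.

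## 2. Structure of the equation

For $\alpha\ne1$ set
$$L(j)=\frac{1}{\alpha-1}\frac{\Gamma(|j|+\alpha/2)}{\Gamma(|j|+1-\alpha/2)},\qquad \mu(\xi)=\frac{\xi^{\alpha-1}}{\alpha-1}.$$
For $\alpha=1$ set $L(j)=(\Gamma'/\Gamma)(|j|+\frac12)$ and $\mu(\xi)=\log\xi$. Let
$$\omega(j)=jL(j),\qquad \kappa=2\Gamma(2-\alpha)\sin(\pi\alpha/2),$$
and from now on write $\Delta=|e^{ix}-e^{iy}|$.

We use the following explicit computations from [BCGS, §3], valid for $0<\alpha<2$ and $j\ge1$:
$$\Lambda v(x):=\kappa^{-1}\int(v(x)-v(y))\Delta^{-\alpha}dy=(L(D)-L(0))v(x), \tag{2.1}$$
$$L(j)=\mu(j)+O(j^{\alpha-3}), \tag{2.2}$$
$$\omega(j+1)-2\omega(j)+\omega(j-1)=\alpha j\,\frac{\Gamma(j-1+\alpha/2)}{\Gamma(j+2-\alpha/2)}\gtrsim j^{\alpha-2}. \tag{2.3}$$
The same section shows that the Fourier coefficients of $|1-e^{ix}|^{2-\alpha}$ are $O(\langle j\rangle^{\alpha-3})$.

Rescaling time and passing to a rotating frame do not affect the theorems, since $N$ and $\eta$ are arbitrary. We may therefore write (1.1) as
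$$f_t=\mathcal X(f):=-\partial_xG(f),\qquad G(f)=-\kappa^{-1}(\psi(f)-\psi(0))+c_*f,$$
where $c_*$ is chosen so that $G'(0)1=L(0)$.

**Lemma 2.1.** For each integer $r\ge0$, the map $G:H^{r+2}\to H^r$ is analytic and equivariant. Its derivative is symmetric, and $G'(0)=L(D)$. Moreover
$$G'(f)=\tfrac12\big(aL(D)+L(D)a\big)+V+\mathcal S,\qquad a=|X'|^{-\alpha}. \tag{2.4}$$
Here $V=V(f)$ is a real function, analytic and equivariant as a map $H^{r+4}\to H^r$, with $V(0)=0$. For $f$ small in $H^{11}$,
$$|\mathcal S_{kl}|\lesssim\langle k-l\rangle^{-2}\langle l\rangle^{\alpha-3}.$$

*Proof.* Put $Q=(X(x)-X(y))/(e^{ix}-e^{iy})$. When $X=e^{ijx}$, this is a sum of $|j|$ exponentials with frequencies $O(|j|)$. Hence $X\mapsto Q$ is bounded from $H^{r+2}$ to $C^r(\mathbb T^2)$. Since $Q=1$ at $f=0$, the symmetric function $b=|Q|^{-\alpha}\in C^r(\mathbb T^2)$ depends analytically on $f\in H^{r+2}$.

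With $y=x-z$, the last integrand in (1.1) is therefore analytic in $f$ with values in $C^r_x$, and has norm $O(|z|^{1-\alpha})$. This is integrable, so $G$ is analytic. Equivariance follows from rotation invariance.

Fix $x$ and let $v(x)=0$. Replacing $f$ by $f+tv$ does not move $X(x)$, so polar coordinates give
$$\psi(f+tv)(x)-\psi(f)(x)=\int_{\mathbb T}\int_0^{tv(y)}\big|X(x)-\sqrt{1+2f(y)+2\tau}\,e^{iy}\big|^{-\alpha}d\tau\,dy.$$
The distance here is $\gtrsim\Delta$, and $|v(y)|\lesssim\Delta$. So we can differentiate at $t=0$ by dominated convergence. Writing a general $v$ as $v(x)\cdot1+(v-v(x))$, we obtain
$$G'(f)v=(G'(f)1)\,v+\kappa^{-1}\int(v(x)-v(y))\,b(x,y)\,\Delta^{-\alpha}dy .$$
This operator is symmetric, and it equals $L(D)$ at $f=0$.

The function $b-\frac12(a(x)+a(y))$ is symmetric and vanishes on the diagonal, so it vanishes there to second order. Write it as $\Delta^2\tilde b$. Then $\tilde b\in C^r(\mathbb T^2)$ is analytic in $f\in H^{r+4}$. Formula (2.4) follows, with
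$$V=G'(f)1-L(0)a-\tfrac12\Lambda a+\kappa^{-1}\!\int\Delta^{2-\alpha}\tilde b\,dy,\qquad \mathcal Sv=-\kappa^{-1}\!\int\Delta^{2-\alpha}\tilde b\,v(y)\,dy .$$
Expanding $\tilde b\in C^7$ in a double Fourier series gives
$$|\mathcal S_{kl}|\lesssim\sum_{m+n=k-l}(1+|m|+|n|)^{-7}\langle l+n\rangle^{\alpha-3}\lesssim\langle k-l\rangle^{-2}\langle l\rangle^{\alpha-3}.\qquad\blacksquare$$

Since $G'$ is symmetric, $G$ is the $L^2$ gradient of $H(f)=\int_0^1\langle G(tf),f\rangle dt$. This Hamiltonian is analytic on $H^2$ and translation invariant, with quadratic part $H_2=\frac12\sum L(j)|f_j|^2$. Translation invariance gives $\langle G(f),f_x\rangle=0$, so **$\|f(t)\|_0$ is conserved**.

## 3. Small divisors

For a tuple $\mathbf j=(j_1,\dots,j_n)$ of nonzero integers, let
$$m(\mathbf j)=\sum j_i,\qquad \Omega(\mathbf j)=\sum\omega(j_i),\qquad |\mathbf j|=\max|j_i| .$$
Call $\mathbf j$ *paired* if every $k$ occurs in it as often as $-k$.

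**Lemma 3.1.** If $\mathbf j$ is unpaired, has length 3 or 4, and $m(\mathbf j)=0$, then $|\Omega(\mathbf j)|\gtrsim|\mathbf j|^{-2}$.

*Proof.* Summing (2.3) twice gives, for $k\ge0$ and $j,l\ge1$,
$$\omega(k+j+l)-\omega(k+j)-\omega(k+l)+\omega(k)\gtrsim(k+j+l)^{-2}.$$
The case $k=0$ handles length 3. Applied twice, it handles length 4 with three entries of the same sign. The case $k\ge1$ handles two entries of each sign. ∎

For SQG, $\Omega(\mathbf j)$ is rational whenever $m(\mathbf j)=0$, so nontrivial resonances of high order do exist. The next lemma shows that they cannot create waves above certain cutoffs. Its proof adapts the classical prime-denominator argument for harmonic sums (cf. [EN]).

**Lemma 3.2 (prime barriers).** Let $\alpha=1$, let $2K+1$ be prime, and let $m(\mathbf j)=0$. Suppose that $\mathbf j$ has either exactly one entry of modulus greater than $K$, or exactly two such entries and they have the same sign. Then $|\Omega(\mathbf j)|\ge9^{-|\mathbf j|}$.

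*Proof.* Since $L(j)=L(0)+2\sum_{l=1}^{|j|}(2l-1)^{-1}$ and $m(\mathbf j)=0$,
$$\Omega(\mathbf j)=2\sum_{l\ge1}\frac{c_l}{2l-1},\qquad c_l=\sum_{i:\,|j_i|\ge l}j_i .$$
We may assume that the large entries are positive. Put $k=|\mathbf j|\ge K+1$, and let $\ell$ be the largest prime not exceeding $2k-1$. Then $\ell\ge2K+1$, and $\ell>k$ by Bertrand's postulate. So $\ell$ is the only denominator in the sum that is divisible by $\ell$.

Its numerator $c_{(\ell+1)/2}$ is a sum of one or two integers in $[(\ell+1)/2,\ell-1]$. It therefore lies in $(0,\ell)$ or in $(\ell,2\ell)$, and is not divisible by $\ell$. Hence $\Omega(\mathbf j)\neq0$. The denominator of $\Omega(\mathbf j)$ divides $\operatorname{lcm}(1,\dots,2k)$, which is at most $3^{2k}$ [Ha]. ∎

Call $\alpha\ne1$ *Diophantine* if for every $p$ there is $\tau\ge1$ such that
$$|\Omega(\mathbf j)|\ge K^{-\tau} \tag{3.1}$$
for all integers $K\ge2$ and all unpaired tuples of length at most $p$ with $|\mathbf j|\le K$. When $\alpha>1$, we require this only for tuples with $m(\mathbf j)=0$. Let $\mathcal N$ consist of $1$ and the non-Diophantine values.

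**Lemma 3.3.** The set $\mathcal N$ has Hausdorff dimension zero.

*Proof.* Fix $p$ and a compact interval $I$ in $(0,1)$ or in $(1,2)$. Constants depend only on $p$ and $I$. For a tuple as in the definition, put
$$W(u)=\sum_ij_ie^{-|j_i|u}=\sum_{l=1}^nc_le^{-k_lu},\qquad \varphi(u)=\log(2\sinh(u/2)).$$
Here $1\le n\le p$, the $k_l\le K$ are distinct positive integers, and the $c_l$ are nonzero integers with $|c_l|\le pK$. The Beta integral gives, for $\alpha<1$,
$$F(\alpha):=-\Gamma(2-\alpha)\,\Omega(\mathbf j)=\int_0^\infty W(u)e^{-\alpha\varphi(u)}du .$$
If $W(0)=m(\mathbf j)=0$, this identity extends analytically to $0<\alpha<2$. In either case $|F^{(r)}|\lesssim K^2$ on $I$ for $r\le p$.

We claim that
$$\max_{0\le r<p}|F^{(r)}(\alpha)|\ge K^{-C}\quad\text{for all }\alpha\in I. \tag{3.2}$$
By Rolle's theorem, $W$ has at most $n-1$ real zeros. Let $u_i$ be its sign changes in $(0,\infty)$, and set
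$$Y(z)=\prod_i\frac{z-\varphi(u_i)}{1+|\varphi(u_i)|}.$$
This polynomial has degree less than $p$, and its coefficients are bounded by 1. Since $\varphi$ is increasing, $W\cdot Y(\varphi)$ has constant sign. Hence
$$|Y(-\partial_\alpha)F|=\int_0^\infty|W|\,|Y(\varphi)|\,e^{-\alpha\varphi}du. \tag{3.3}$$

Evaluate $W$ at the points $u=(1+r/n)/K$, $0\le r<n$. This gives a Vandermonde system for the numbers $c_le^{-k_l/K}$, with nodes $e^{-k_l/(nK)}$ separated by $\gtrsim1/K$. So $|W|\ge K^{-C}$ at one of these points. As $|W'|\lesssim K^2$, a bound of the same form holds on a subinterval of $[1/K,2/K]$ of length $K^{-C}$.

On a further subinterval of length $K^{-C}$, the distance to every $u_i$ is at least $K^{-C}$. There $|Y(\varphi)|\ge K^{-C}$, because $\varphi'\ge\frac12$ everywhere and $|\varphi|\lesssim\log K$ on $[1/K,2/K]$. Also $e^{-\alpha\varphi}\gtrsim1$ there. Thus (3.3) implies (3.2).

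Now split $I$ into $K^C$ intervals, on each of which one fixed derivative of order $r<p$ satisfies $|F^{(r)}|\ge K^{-C}$. Consider the set $\{|F|\le CK^{-\tau}\}$ in such an interval, with $\tau$ large. It is empty if $r=0$. Otherwise it has $O(1)$ components by Rolle's theorem, and an $r$-th finite difference shows that each has length at most $K^{C-\tau/p}$.

Summing over tuples, the set where (3.1) fails for a given $K$ is covered by $K^C$ intervals of length $K^{C-\tau/p}$. So the dimension of the set where it fails for infinitely many $K$ tends to 0 as $\tau\to\infty$.

Finally, if no $\tau$ works for a given $\alpha$, then for every $\tau$ the bound fails for infinitely many $K$. Indeed, either some $\Omega(\mathbf j)$ vanishes, or finitely many failures could be removed by increasing $\tau$. A countable union over $p$ and $I$ completes the proof. ∎

## 4. High frequencies

We now show that a tail which is extremely small in a weak norm stays small in $H^s$. For $\alpha\ge1$ this needs no arithmetic assumption.

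**Proposition 4.1.** Let $\alpha\in[1,2)$, or let $\alpha\in(0,1)$ be Diophantine. There are an integer $M\ge2N+6$ and $c_0>0$ such that the following holds for small $\varepsilon$. Let $2\le K\le\varepsilon^{-c_0}$ and $T\le\varepsilon^{-N}$. Let $f\in C([0,T];H^s)$ be a solution with
$$\sup_{[0,T]}\|f\|_s\le\varepsilon^{1/2},\qquad \sup_{[0,T]}\|\Pi_K^\perp f\|_{-1/2}\le\varepsilon^M,\qquad \|\Pi_K^\perp f(0)\|_s\le\varepsilon^3 .$$
Then $\sup_{[0,T]}\|\Pi_K^\perp f\|_s\le\varepsilon^2$.

*Proof.* Constants $C$ depend only on $\alpha,N,s$. We choose $c_0$ so small that every factor $K^C$ below is at most $\varepsilon^{-1/4}$.

Put $\delta=1-\alpha/2$. Choose $A$ with $A\delta\ge N+4$, and also with $A|\alpha-1|\ge1$ if $\alpha\ne1$. Choose an integer $M\ge A(s+1)+2N+6$.

Fix a dyadic number $\lambda\ge\varepsilon^{-A}$ and put $\beta=1+|\mu(\lambda)|$. Note that $\beta/\lambda+\lambda^{\alpha-2}\lesssim\lambda^{-\delta}$. Let $P$ and $\tilde P$ be the projections on the frequency intervals $[\lambda/4,8\lambda]$ and $[\lambda/8,16\lambda]$.

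### Step 1. Paralinearization

We claim that
$$\|P\big(G(f)-G'(f)\tilde Pf\big)\|_0\lesssim\lambda^{-s-3}. \tag{4.1}$$
Write $f=f^\flat+f^\sharp$ with $f^\flat=\Pi_{\lambda^{3/4}}f$. Since $G:H^2\to L^2$ is analytic and $\tilde Pf=\tilde Pf^\sharp$, both
$$G(f)-G(f^\flat)-G'(f^\flat)f^\sharp\qquad\text{and}\qquad(G'(f)-G'(f^\flat))\tilde Pf$$
have $L^2$ norm $\lesssim\|f^\sharp\|_2^2\le\lambda^{-3(s-2)/2}\le\lambda^{-s-3}$.

Translating $f^\flat$ by $\vartheta$ multiplies $G(f^\flat)_k$ by $e^{ik\vartheta}$ and $G'(f^\flat)_{kl}$ by $e^{i(k-l)\vartheta}$. Differentiate $n$ times in $\vartheta$, using the chain rule and the bound $\|\partial_x^if^\flat\|_2\le\lambda^{3i/4}$. This gives
$$|G(f^\flat)_k|\lesssim_n(\lambda^{3/4}/|k|)^n,\qquad |G'(f^\flat)_{kl}|\lesssim_n\langle l\rangle^2(\lambda^{3/4}/|k-l|)^n .$$
If $k\in[\lambda/4,8\lambda]$ and $l\notin[\lambda/8,16\lambda]$, then $|k-l|\gtrsim\lambda+|l|$. So $PG(f^\flat)$ and $PG'(f^\flat)(1-\tilde P)f^\sharp$ decay faster than any power of $\lambda$. This proves (4.1).

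### Step 2. Weyl calculus

For a symbol $q(x,\xi)$, let $\hat q(m,\xi)$ be its Fourier coefficients in $x$, and define
$$\operatorname{Op}(q)_{kl}=\hat q\big(k-l,\tfrac{k+l}2\big),\qquad |q|_*=\max_{i+i'\le6}\sup|\partial_x^i(\lambda\partial_\xi)^{i'}q| .$$
Schur's test gives three facts about operators on $L^2$.

**(W1)** We have $\|\operatorname{Op}(q)\|\lesssim|q|_*$. The operator is self-adjoint if $q$ is real.

**(W2)** We have $[\operatorname{Op}(q),\operatorname{Op}(h)]=i\operatorname{Op}(h_\xi q_x-h_xq_\xi)+O(\lambda^{-2}|q|_*|h|_*)$.

**(W3)** Let $I\subset\mathbb Z$, and suppose $q$ equals a constant $q_0$ whenever $\operatorname{dist}(\xi,I)\le\lambda/8$. Then $(\operatorname{Op}(q)-q_0)1_I(D)$ and $1_I(D)(\operatorname{Op}(q)-q_0)$ are $O(\lambda^{-3}|q|_*)$.

For (W2), with $\xi=(k+l)/2$, the product $\operatorname{Op}(q)\operatorname{Op}(h)$ has entries
$$\sum_{m+m'=k-l}\hat q(m,\xi+m'/2)\,\hat h(m',\xi-m/2).$$
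Expand to first order about $\xi$. Each remainder is $O(\lambda^{-2}\langle m\rangle^{-2}\langle m'\rangle^{-2}|q|_*|h|_*)$. For (W3), only entries with $|k-l|\ge\lambda/4$ contribute.

Put $v=|D|^{-1/2}f$ and
$$h(t,x,\xi)=(a\mu(\xi)+V)\,\xi\,\phi(\xi/\lambda),$$
where $\phi\in C_c^\infty(0,\infty)$ is real and equals 1 on $[1/8,16]$. Then $h$ is real and $|h|_*\lesssim\lambda\beta$.

Let $k,l\in[\lambda/8,16\lambda]$, $m=k-l$ and $\xi=(k+l)/2$. By Taylor's formula and (2.2),
$$\sqrt{kl}=\xi+O(m^2/\lambda),\qquad \tfrac12(L(k)+L(l))=\mu(\xi)+O(\langle m\rangle^2\lambda^{\alpha-3}).$$
So (2.4) gives $\sqrt{kl}\,G'(f)_{kl}=\operatorname{Op}(h)_{kl}+O(\langle m\rangle^{-2}\lambda^{-\delta})$. Together with (4.1), this yields
$$i\,Pv_t=P\operatorname{Op}(h)\tilde Pv+O_{L^2}\big(\lambda^{-\delta}\|\tilde Pv\|_0+\lambda^{-s-2}\big). \tag{4.2}$$

### Step 3. Non-resonant windows

Let $d=2N+5$ and $\nu(J)=(J\mu(J))'$. We claim that there are intervals
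$$I_1\subset[0.6\lambda,0.7\lambda],\qquad I_2\subset[3.4\lambda,3.6\lambda],$$
each of length at least $K^{-C}\lambda$, such that
$$|m(\mathbf j)\nu(J)-\Omega(\mathbf j)|\ge K^{-C}\beta\qquad(J\in I_1\cup I_2) \tag{4.3}$$
for all tuples of length at most $d$ with $|\mathbf j|\le K$ and $m(\mathbf j)\ne0$. Note that $|\Omega(\mathbf j)|\lesssim K^2$.

- If $\alpha>1$, then $\nu(J)\asymp\beta\gtrsim\varepsilon^{-1}$, and the first term in (4.3) dominates.
- If $\alpha<1$, then $\beta\asymp1$ and $|\nu(J)|\lesssim\varepsilon$. The tuple is unpaired, so the second term dominates by (3.1).
- If $\alpha=1$, then $\nu(J)=1+\log J$ ranges over an interval of fixed length on each of the two ranges. There are at most $K^C$ numbers $\Omega/m$. So we can choose $I_1,I_2$ on which $\nu$ stays at distance $K^{-C}$ from all of them. This gives (4.3) when $\beta\le C_1K^2$. When $\beta>C_1K^2$ with $C_1$ large, we have $|\nu-\Omega/m|\ge\beta/2$ directly.

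### Step 4. Almost invariant curves

For $J\in I_1\cup I_2$ we construct a real function $\rho(t,x,J)$ such that
$$\rho=1+O(K^C\varepsilon^{1/2}),\qquad \rho_t=O(K^C),\qquad \mathfrak e:=\rho_t+\partial_x\big(a\rho\,\mu(J\rho)+V\rho\big)=O(K^C\varepsilon^{N+3}). \tag{4.4}$$
These bounds will hold for all derivatives of order at most 7 in $(x,J/\lambda)$. The last one says that the curves $\xi=J\rho$ are almost transported by the Hamiltonian flow of $h$.

Let $\rho_0(f)$ be $|X'|$ divided by its mean. Then $a\rho_0^\alpha$ is independent of $x$; this is the flattening of the principal symbol used in [BCGS]. Since $\rho_0$ has mean one, we have $\partial_t\rho_0=\partial_xU(f)$, where $U(f)=\partial_x^{-1}\big(d\rho_0(f)[\mathcal X(f)]\big)$.

Write $\rho=\rho_0+z/\beta$. Then $\mathfrak e=\beta^{-1}z_t+\partial_x\mathcal F(f,z,J)$, where
$$\mathcal F=U+\mu(J)\,a\,(\rho^\alpha-\rho_0^\alpha)+V\rho+1_{\alpha=1}\,a\rho\log\rho .$$
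By Lemma 2.1, $\mathcal F$ is equivariant and analytic from a fixed ball of $H^{15}\times H^{10}$ to $H^{10}$. It is bounded there uniformly in $\lambda$, and so are its $\lambda\partial_J$ derivatives. The reason is that $|(\lambda\partial_J)^i\mu(J)|\lesssim\beta$, while $\rho^\alpha-\rho_0^\alpha=O(\|z\|_{10}/\beta)$. Moreover,
$$\mathcal F(0,0,J)=0,\qquad \partial_z\mathcal F(0,0,J)=\nu(J)/\beta .$$

We take $z$ to be a polynomial in $u=\Pi_Kf$:
$$z(u)=\sum_{n=1}^d\ \sum_{|\mathbf j|\le K,\ m(\mathbf j)\ne0}z_{\mathbf j}(J)\,u_{j_1}\cdots u_{j_n}e^{im(\mathbf j)x}.$$
We choose the coefficients so that the Taylor terms of degree at most $d$ vanish in
$$\mathcal E(u)=\beta^{-1}dz(u)[\Pi_K\mathcal X(u)]+\partial_x\mathcal F(u,z(u),J).$$

The map $\mathcal E$ is equivariant and has mean zero in $x$. So its Taylor series contains only monomials of the form above, with $m(\mathbf j)\neq0$. Since $\mathcal X(u)=-i\omega(D)u+O(u^2)$, the coefficient of such a monomial is
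$$i\beta^{-1}\big(m(\mathbf j)\nu(J)-\Omega(\mathbf j)\big)z_{\mathbf j}+r_{\mathbf j},$$
where $r_{\mathbf j}$ depends only on terms of $z$ of lower degree. By (4.3) we can solve for $z_{\mathbf j}$ recursively. The resulting $z$ is real, because the divisor is odd under $\mathbf j\mapsto-\mathbf j$.

By induction and Cauchy's estimates, the $z_{\mathbf j}$ and their first seven $\lambda\partial_J$ derivatives are $O(K^C)$. Thus $\mathcal E$ and these derivatives are holomorphic and bounded by $K^C$ in $H^9$ on a ball of radius $K^{-C}$. They vanish to order $d+1$ at $0$, so along the solution they are $O(K^C\varepsilon^{(d+1)/2})=O(K^C\varepsilon^{N+3})$.

Finally, $u_t=\Pi_K\mathcal X(f)$, and therefore $\|\mathfrak e-\mathcal E(u)\|_9\le K^C\|f-u\|_{15}$. The same holds for the $\lambda\partial_J$ derivatives. Interpolation between $H^{-1/2}$ and $H^s$ gives $\|f-u\|_{15}\le\varepsilon^{M/2}\le\varepsilon^{N+3}$. This proves the last bound in (4.4). The first two follow directly from the formula for $\rho$.

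### Step 5. An almost conserved cutoff

Choose a smooth $\chi(J)$ that equals 0 to the left of $I_1$ and to the right of $I_2$, and equals 1 between them. Take it locally constant near the endpoints of $I_1$ and $I_2$, with $(\lambda\partial_J)^i\chi=O(K^C)$ for $i\le7$.

By (4.4), $\Xi=J\rho(t,x,J)$ is increasing in $J$ on each window, with $\partial_J\Xi$ close to 1. Define $q$ on the two resulting strips by
$$q(t,x,\Xi(t,x,J))=\chi(J).$$
Extend $q$ by 1 between the strips and by 0 outside them. Then $q=1$ for $\xi\in[3\lambda/4,3\lambda]$, and $q=0$ for $\xi\notin[\lambda/2,4\lambda]$.

On the strips, $q_t=-q_\xi\Xi_t$ and $q_x=-q_\xi\Xi_x$. Hence
$$q_t+h_\xi q_x-h_xq_\xi=-q_\xi\big(\Xi_t+\partial_x[h(t,x,\Xi)]\big)=-Jq_\xi\,\mathfrak e .$$
Off the strips the left side is zero. By (4.4) and implicit differentiation,
$$|q|_*+|q_t|_*\le K^C,\qquad |q_t+h_\xi q_x-h_xq_\xi|_*\le\varepsilon^{N+2}. \tag{4.5}$$

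### Step 6. Energy estimate

Put $y=\operatorname{Op}(q)Pv$ and $n_\lambda(t)=\|\tilde Pv(t)\|_0$. By (W3), both $\operatorname{Op}(q)(1-P)$ and $\operatorname{Op}(q_t)(1-P)$ are $O(K^C\lambda^{-3})$. Also $\|\operatorname{Op}(h)\|\lesssim\lambda^2$. So (4.2) gives
$$iy_t-\operatorname{Op}(h)y=\big(i\operatorname{Op}(q_t)+[\operatorname{Op}(q),\operatorname{Op}(h)]\big)\tilde Pv+O_{L^2}\big(K^C\lambda^{-\delta}n_\lambda+K^C\lambda^{-s-2}\big).$$
By (W1), (W2), (4.5) and the choice of $A$, the right side is $O(\varepsilon^{N+2}n_\lambda+K^C\lambda^{-s-2})$ in $L^2$. Since $\operatorname{Op}(h)$ is self-adjoint, this bounds the growth of $\|y\|_0$. Applying (W3) on $[\lambda,2\lambda)$, we obtain
$$\|1_{[\lambda,2\lambda)}(D)v(t)\|_0\lesssim K^Cn_\lambda(0)+\varepsilon\, n_\lambda(t)+\varepsilon^{N+2}\int_0^tn_\lambda+K^C\varepsilon^{-N}\lambda^{-s-2}.$$

Multiply by $\lambda^{s+1/2}$ and take the $\ell^2$ norm over dyadic $\lambda\ge\varepsilon^{-A}$, using Minkowski's inequality for the integral. Note that $\lambda/8>K$. Negative frequencies are controlled because $f$ is real. The remaining frequencies, $K<|j|\le2\varepsilon^{-A}$, contribute $O(\varepsilon^{M-A(s+1/2)})=O(\varepsilon^3)$ to the $H^s$ norm.

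With $E=\sup_{[0,T]}\|\Pi_K^\perp f\|_s$, we conclude that $E\lesssim K^C\varepsilon^3+\varepsilon E$. Hence $E\le\varepsilon^2$. ∎

## 5. A finite-dimensional normal form

We work on functions of mean zero. For a Hamiltonian $F$, write $X_F=-\partial_x\nabla F$, so that $dF[X_{F'}]=-dF'[X_F]$. For an even weight $w$ with $0\le w\le1$, define
$$\mathcal A_w(g)=\sum_{j>0}w(j)\frac{|g_j|^2}{j}.$$
For a monomial $g_{\mathbf j}=g_{j_1}\cdots g_{j_n}$,
$$dg_{\mathbf j}[X_{H_2}]=-i\Omega(\mathbf j)g_{\mathbf j},\qquad dg_{\mathbf j}[X_{\mathcal A_w}]=-i\Big(\sum_i\operatorname{sgn}(j_i)w(j_i)\Big)g_{\mathbf j}. \tag{5.1}$$

Fix $p\ge4$ and $\Theta\ge K\ge2$. In this section, constants depend only on $\alpha$ and $p$. Call a tuple *admissible* if its length is between 3 and $p$, $m(\mathbf j)=0$, and $|\mathbf j|\le pK$. Let $\mathcal B$ be a set of admissible tuples, invariant under permutations and under $\mathbf j\mapsto-\mathbf j$, on which $|\Omega|\ge1/\Theta$.

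**Lemma 5.1.** There is a real, equivariant, symplectic change of variables $\Phi$, preserving the $L^2$ norm, with the following properties.

1. We have $\Phi^{\pm1}(g)=g+\phi_\pm(\Pi_{pK}g)$. The maps $\phi_\pm$ take values in the range of $\Pi_{pK}$ and vanish to second order at 0. They are holomorphic and bounded by 1 on a ball of radius $\Theta^{-C}$.
2. On $\|g\|_2\le\Theta^{-C}$ we have $H\circ\Phi=H_2+Z_3+\dots+Z_p+R$. Each $Z_n$ is a translation-invariant homogeneous polynomial of degree $n$ on $H^2$, of norm at most $\Theta^C$, with no monomials indexed by $\mathcal B$. The remainder satisfies $|dR(g)[v]|\le\Theta^C\|g\|_2^p\|v\|_2$.

*Proof.* We treat the degrees $n=3,\dots,p$ in turn. Suppose the current Hamiltonian is translation invariant, holomorphic and bounded on an $H^2$ ball of radius $\Theta^{-C}$. By Cauchy's estimates, its coefficients $h_{\mathbf j}$ with $\mathbf j\in\mathcal B$ of length $n$ are $O(\Theta^C)$. Summing over these tuples, put
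$$F=\sum\frac{ih_{\mathbf j}}{\Omega(\mathbf j)}\,g_{\mathbf j}.$$
This is a real, translation-invariant polynomial in the modes $|j|\le pK$, with coefficients $O(\Theta^C)$.

The time-one flow of $X_F$ is defined on a smaller ball of radius $\Theta^{-C'}$. It is symplectic, equivariant and $L^2$-preserving, and it fixes all other modes. Composing with it leaves the degrees below $n$ unchanged, and adds $dH_2[X_F]=-\sum h_{\mathbf j}g_{\mathbf j}$ in degree $n$.

Let $\Phi$ be the composition of these $p-2$ flows. Cauchy's estimates give the stated bounds. ∎

Put $Z^\flat(g)=\sum_nZ_n(\Pi_{pK}g)$. It is a sum of admissible monomials not indexed by $\mathcal B$, with coefficients $O(\Theta^C)$.

**Lemma 5.2.** Let $f$ be an $H^s$ solution with $\|f\|_2\le\Theta^{-C}$, and let $g=\Phi^{-1}(f)$. If $w(j)=1$ for $|j|>K$, then
$$\frac d{dt}\mathcal A_w(g)=-dZ^\flat[X_{\mathcal A_w}]+O\Big(\Theta^C\big(\|\Pi_K^\perp g\|_2^2\,\|w(D)g\|_2+\|g\|_2^{p+1}\big)\Big). \tag{5.2}$$

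*Proof.* The map $\Phi$ is the product of a finite-dimensional symplectic map and the identity. Hence $g_t=X_{H\circ\Phi}(g)$, and the left side of (5.2) equals $-d(H\circ\Phi)[X_{\mathcal A_w}]$.

We have $\|X_{\mathcal A_w}\|_2=\|w(D)g\|_2$, so no derivatives are lost. The term $H_2$ contributes zero, and $R$ contributes $O(\Theta^C\|g\|_2^{p+1})$.

Split $g=g^0+g^1+g^2$ according to the ranges $|j|\le K$, $K<|j|\le pK$ and $|j|>pK$. Call $g^1$ and $g^2$ *high*. Expand each $Z_n$ multilinearly. The terms without $g^2$ form $Z^\flat$. A nonzero term containing $g^2$ has at least two high factors, because the frequencies sum to zero.

If such a term has at least three high factors, its contribution is $O(\Theta^C\|\Pi_K^\perp g\|_2^3)$.

If it has exactly two, their frequencies have opposite signs: one exceeds $pK$ in modulus, while their sum has modulus at most $(p-2)K$. By (5.1), the contributions from differentiating these two factors cancel. Differentiating a factor $g^0$ gives $O(\Theta^C\|\Pi_K^\perp g\|_2^2\|w(D)g\|_2)$.

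Since $\|\Pi_K^\perp g\|_2\le\|w(D)g\|_2$, this proves (5.2). ∎

## 6. Proof of the theorems

For Theorems A and B, put $\eta=1/4$ and $T_*=\varepsilon^{-N}$. For Theorem C, put $N=3$ and $T_*=\varepsilon^{-3+\eta}$. Take $M$ and $c_0$ from Proposition 4.1, and set
$$p=5M,\qquad \Theta=\varepsilon^{-c}.$$
Below, the exponents $C$ depend only on $\alpha,p,s$. We fix $0<c<\min(c_0,1)$ so small that every factor $\Theta^C$ is at most $\varepsilon^{-\eta/2}$. The parameters $\sigma$, $s_*$ and $r$ are chosen after $c$, and $\varepsilon_0$ is chosen last.

### Choice of cutoff and weight

In each case we choose $K'\le K\le\Theta$, a set $\mathcal B$ as in Section 5, and a weight $w$ equal to 1 for $|j|>K$. They will satisfy
$$\|\Pi^\perp_{K'/p}f(0)\|_s\le\varepsilon^{M+1},\qquad w(j)\le\varepsilon^{2M}\ \text{ for }|j|\le K'. \tag{6.1}$$
We also estimate $\mathcal Z:=|dZ^\flat[X_{\mathcal A_w}]|$ for $\|g\|_0\le\varepsilon$.

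**Theorem A.** By Bertrand's postulate, choose $K$ with $2K+1$ prime and
$$\frac{\log\Theta}{8p}\le K\le\frac{\log\Theta}{3p}.$$
Take $K'=K$ and $w=1_{|j|>K}$. Let $\mathcal B$ consist of the admissible tuples described in Lemma 3.2. On $\mathcal B$ we have $|\Omega|\ge9^{-pK}\ge1/\Theta$.

The tail in (6.1) is $\lesssim\varepsilon e^{-\sigma K/(2p)}\le\varepsilon^{1+\sigma c/(16p^2)}$. So (6.1) holds for large $\sigma$.

A monomial of $Z^\flat$ has either no entries of modulus above $K$, or two of opposite signs, or at least three. The first two kinds contribute zero, by (5.1). Hence $\mathcal Z\le\Theta^C\mathcal A_w^{3/2}$.

**Theorem B.** Take $\tau$ from (3.1), $K'=K=\lfloor\Theta^{1/(2\tau)}\rfloor$ and $w=1_{|j|>K}$. Let $\mathcal B$ consist of all unpaired admissible tuples. On $\mathcal B$ we have $|\Omega|\ge(pK)^{-\tau}\ge1/\Theta$.

Since $K'$ is comparable to a positive power of $1/\varepsilon$, (6.1) holds for large $s_*$. All monomials of $Z^\flat$ are paired, so $\mathcal Z=0$ for every weight.

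**Theorem C.** Take $K=\lfloor\Theta^{1/3}\rfloor$, $K'=\sqrt K$ and $w(j)=\min(1,|j|/K)^{2r}$. Let $\mathcal B$ consist of the unpaired admissible tuples of length 3 or 4. Lemma 3.1 gives $|\Omega|\ge1/\Theta$ on $\mathcal B$. Condition (6.1) holds for large $r$ and $s_*$.

Only monomials of degree at least 5 contribute to $\mathcal Z$. Let $j_1,j_2$ be the two entries of largest modulus in such a monomial. Since $m(\mathbf j)=0$, their moduli differ by a factor of at most $p$. So every entry satisfies $w(j_i)\le p^r\sqrt{w(j_1)w(j_2)}$.

We have $\sqrt{w(j)}\,|g_j|\le\sqrt{pK\mathcal A_w}$ for $|j|\le pK$, and each remaining factor is at most $\varepsilon$. Hence $\mathcal Z\le p^r\Theta^C\varepsilon^3\mathcal A_w$.

### The bootstrap

Suppose the solution exists on $[0,T]$, with $T\le T_*$, and satisfies $\|f\|_s\le\varepsilon^{1/2}$ there. Let $g=\Phi^{-1}(f)$ and $\mathcal A(t)=\mathcal A_w(g(t))$. Conservation of the $L^2$ norm and Lemma 5.1 give
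$$\|g\|_0=\|f\|_0\le\varepsilon,\qquad \|g-f\|_s\le\Theta^C\varepsilon^2,\qquad \|g\|_s\le2\varepsilon^{1/2}. \tag{6.2}$$

We first estimate $\mathcal A(0)$. By equivariance, the Taylor polynomial of $\Phi^{-1}$ of degree $p$, evaluated at $\Pi_{K'/p}f(0)$, has only frequencies $|j|\le K'$. Also, $\Phi^{-1}$ is Lipschitz in $L^2$ with constant $\Theta^C$. Therefore
$$\|\Pi_{K'}^\perp g(0)\|_0\le\Theta^C(\varepsilon^{M+1}+\varepsilon^{p+1}).$$
Together with (6.1), this gives $\mathcal A(0)\le\varepsilon^{2M+1}$.

By interpolation,
$$\|\Pi_K^\perp g\|_2\le\|w(D)g\|_2\le\|w(D)g\|_{-1/2}^{5/6}\,\|g\|_{29/2}^{1/6}\lesssim\mathcal A^{5/12}. \tag{6.3}$$
So Lemma 5.2 and the bounds on $\mathcal Z$ show that, as long as $\mathcal A\le\varepsilon^{2M}$,
$$|\mathcal A'|\le\Theta^C(\mathcal A^{5/4}+\varepsilon^{p/2})\le\varepsilon^{5M/2-1}.$$
In Theorem C there is an additional term, bounded by $p^r\varepsilon^{3-\eta/2}\varepsilon^{2M}$.

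Since $M\ge2N+6$, integration gives $\mathcal A\le2\varepsilon^{2M+1}$, with an additional $p^r\varepsilon^{2M+\eta/2}$ in Theorem C. For small $\varepsilon$, continuity then yields $\mathcal A\le\frac12\varepsilon^{2M}$ on all of $[0,T]$.

The map $\Phi$ fixes the modes above $pK$. Hence $\|\Pi_{pK}^\perp f\|_{-1/2}\le\varepsilon^M$ on $[0,T]$. Proposition 4.1 applies with the cutoff $pK\le\varepsilon^{-c_0}$, and gives $\|\Pi_{pK}^\perp f\|_s\le\varepsilon^2$. Therefore
$$\|f(t)\|_s\le(pK)^s\varepsilon+\varepsilon^2\le\varepsilon^{1-\eta}. \tag{6.4}$$
This strictly improves the bootstrap assumption. By continuity and (LWP), the solution exists on $[0,T_*]$ and satisfies (6.4) there.

This proves Theorem C. It also proves Theorem A, because in that case $pK\le\frac13|\log\varepsilon|$.

### The remaining bounds in Theorem B

Fix $1\le k\le K$. Apply (5.2) to the weights $1_{|j|>K}+1_{|j|=k}$ and $1_{|j|>K}$, and subtract. Since $\mathcal Z=0$ for both weights, (6.3) gives
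$$\Big|\frac d{dt}|g_k|^2\Big|\le\Theta^C\varepsilon^{5M/3}.$$
Hence, for $t\le\varepsilon^{-N}$,
$$\big(|g_k(t)|-|g_k(0)|\big)^2\le\big||g_k(t)|^2-|g_k(0)|^2\big|\le\Theta^C\varepsilon^M .$$
Above the cutoff we have $\|\Pi_K^\perp g\|_s\le\Theta^C\varepsilon^M+\varepsilon^2$. Combining these bounds with (6.2),
$$\sum_j|j|^{2s}\big(|f_j(t)|-|f_j(0)|\big)^2\le\Theta^C\varepsilon^4\le\varepsilon^3 .$$
In particular $\|f(t)\|_s\le\varepsilon+\varepsilon^{3/2}\le2\varepsilon$. Together with Lemma 3.3, this proves Theorem B. ∎
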